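\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\title{Computing the cofinitary group number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Def}[Theorem]{Definition}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\am}{\mathfrak{a}}
\newcommand{\ag}{\mathfrak{a}_{g}}
\newcommand{\hm}{\mathfrak{hm}}
\newcommand{\nonM}{\mathrm{non}(\mathcal{M})}
\newcommand{\cofM}{\mathrm{cof}(\mathcal{M})}
\newcommand{\BS}{\omega^{\omega}}
\newcommand{\CS}{2^{\omega}}
\newcommand{\cube}{[\omega]^{\omega}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\PP}{\mathscr{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cf}{cf}

\begin{document}
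\begin{abstract}
We prove that there is a maximal cofinitary group of size $\kappa$ if and only if $\kappa \geq \nonM$ and some set of $\kappa$ reals is the intersection of $\kappa$ many $F_\sigma$ sets. The same condition describes the sizes of maximal almost disjoint families of functions. It follows in ZFC that $\ag \leq \ii$, that $\ag \leq \hm$, and that $\ag \leq \am$ unless $\am < \nonM$.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}
Two sets are \emph{almost disjoint}, or \emph{a.d.}, when their intersection is finite. We identify functions with their graphs, so this applies to members of $\BS$ as well as to members of $\cube$. By a \emph{MAD family} in $\cube$, in $\BS$, or in the group $S_\infty$ of permutations of $\omega$, we mean an infinite pairwise a.d.\ subset of that space which is maximal among such subsets. The least sizes of these families are $\am$, $\am_e$, and $\am_p$ respectively.

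A subgroup of $S_\infty$ is \emph{cofinitary} if each of its elements other than the identity has finitely many fixed points, that is, if it is an a.d.\ family. The least size of a maximal cofinitary group is $\ag$. As usual, $\dd$ is the dominating number, $\ii$ is the least size of a maximal independent family, $\nonM$ is the least size of a nonmeager set, and $\cofM = \max\{\dd, \nonM\}$ is the cofinality of the meager ideal. A set $C \subset \CS$ is \emph{homogeneous} if the first place where $x$ and $y$ differ has the same parity for all distinct $x, y \in C$, and $\hm$ is the least number of homogeneous sets covering $\CS$ (see \cite{GKKS}).

The basic difficulty with almost disjointness numbers is to bound them from above. Roitman asked whether $\dd = \aleph_1$ implies $\am = \aleph_1$. Under this hypothesis Raghavan and Shelah \cite{RS} built a MAD family of functions out of $\aleph_1$ compact sets, and Pelayo G\'omez \cite{PG} has now answered the question positively. These arguments are recursions with countable initial segments, and Shelah's model of $\aleph_2 = \dd < \am$ \cite{Sh} shows that they do not extend to larger cardinals. The situation for functions and groups is similar. Each of $\am_e$, $\am_p$, $\ag$ is at least $\nonM$ (\cite[Theorem 2.4.7]{BJ} and \cite{BSZ}). Witnesses of size $\aleph_1$ have been obtained from guessing principles \cite{KZ} and from preservation theorems \cite{FSw}, while template iterations can make $\ag$ larger than $\nonM$ \cite{FT}. We know of no published upper bound for $\ag$ in ZFC other than $\cc$.

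In this paper we determine exactly what is needed for a witness of a given size to exist, in the case of functions and groups. The condition does not mention almost disjointness.
\begin{Def} \label{def:enclosed}
An infinite set $H \subset \CS$ is \emph{enclosed} if $\CS \setminus H$ is the union of at most $|H|$ many $G_\delta$ sets. A cardinal is \emph{enclosed} if it is the size of an enclosed set.
\end{Def}
\begin{Theorem} \label{thm:main}
The following are equivalent for a cardinal $\kappa$.
\begin{enumerate}
\item[(a)] $\kappa$ is enclosed and $\kappa \geq \nonM$.
\item[(b)] There is a maximal cofinitary group of size $\kappa$.
\item[(c)] There is a MAD family in $S_\infty$ of size $\kappa$.
\item[(d)] There is a MAD family in $\BS$ of size $\kappa$.
\end{enumerate}
Thus $\ag$ is the least enclosed cardinal that is at least $\nonM$.
\end{Theorem}
In particular $\am_e$ and $\am_p$ have this value too (compare \cite[Question 48]{FSS}). The use of the formula is that enclosed sets arise in many ways that have nothing to do with functions or groups. Every infinite maximal discrete set for a $\mathbf{\Sigma}^0_3$ hypergraph is enclosed (Lemma \ref{lem:discrete}). So among all the invariants defined from such hypergraphs that are at least $\nonM$, the number $\ag$ is the smallest. We obtain the following in ZFC.
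\begin{Theorem} \label{thm:bounds}
Let $\mathcal{S}$ be the set of sizes of maximal cofinitary groups.
\begin{enumerate}
\item[(a)] The size of every maximal independent family is in $\mathcal{S}$. Hence $\ag \leq \ii$.
\item[(b)] $\hm \in \mathcal{S}$. Hence $\ag \leq \hm$.
\item[(c)] If there is a MAD family in $\cube$ of size $\kappa \geq \nonM$, then $\kappa \in \mathcal{S}$. Hence $\am < \ag$ if and only if $\am < \nonM$.
\item[(d)] If $\CS$ can be partitioned into $\kappa \geq \cofM$ nonempty Borel sets, then $\kappa \in \mathcal{S}$.
\item[(e)] Every singular limit of members of $\mathcal{S}$ is in $\mathcal{S}$.
\end{enumerate}
\end{Theorem}
Part (a) gives a negative answer to the analogue for groups of Vaughan's question whether $\ii < \am$ is consistent. Part (c) bears on a question of Fischer and Schrittesser \cite[Section 6]{FSc} about the possible relations between $\am$ and $\ag$. Part (e) is the analogue of a theorem of Hechler \cite{He} for MAD families in $\cube$.

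The closest earlier work is that of Horowitz and Shelah \cite{HS1, HS2}, who constructed a Borel MAD family in $\BS$ and a Borel maximal cofinitary group; see also \cite{Sc, MS}. We take three ideas from these papers. One starts with functions that code reals, one lets a free group act on finite intervals through finite quotients of large girth, and one alters each generator on a sparse set so that it meets a given permutation. There every permutation is given a generator of its own, so the result has size $\cc$. Here $\kappa$ generators must suffice for all permutations, and the alterations have to be guessed. Definition \ref{def:enclosed} makes the wrong guesses harmless, and Lemma \ref{lem:guess} provides enough right ones.

\section{The construction} \label{sec:construction}
Throughout this section $\kappa \geq \nonM$ and $H \subset \CS$ is an enclosed set of size $\kappa$. We will build a MAD family in $\BS$ and then a cofinitary group, both indexed by $H$. The fact that $H$ is enclosed is used only in the first lemma.
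\begin{Lemma} \label{lem:nodes}
One can assign to each $x \in \CS$ a decreasing sequence $\langle N^x_j : j \in \omega \rangle$ of subsets of $2^{<\omega}$, using at most $\kappa$ different sequences, so that
\begin{enumerate}
\item[(1)] for each $h \in H$ there is $j$ such that no initial segment of $h$ is in $N^x_j$;
\item[(2)] for each $j$ there is $r$ such that every $\sigma \supset x \restrict r$ is in $N^x_j$, except when $x \in H$ and $\sigma \subset x$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $x \in H$ let $N^x_j = \{\sigma : x \restrict j \subset \sigma \not\subset x\}$. Write $\CS \setminus H$ as a union of at most $\kappa$ many $G_\delta$ sets, and write each of these as a decreasing intersection of open sets. For $x \notin H$ pick one of them, say $\bigcap_j O_j$, that contains $x$, and let $N^x_j = \{\sigma : [\sigma] \subset O_j\}$. In both cases (1) and (2) are immediate.
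\end{proof}

A \emph{word over} a set $X$ is a finite string of symbols $x^{\pm 1}$ with $x \in X$; the $x$ that occur are its \emph{letters}. Let $r_n$ be the number of reduced words of length at most $n$ over the set $2^n$ of binary sequences of length $n$. Free groups are residually finite, so we may choose finite groups $\Gamma_n$, and an element of $\Gamma_n$ for each $\sigma \in 2^n$, such that
\begin{enumerate}
\item[(3)] no nonempty reduced word over $2^n$ of length at most $2n$ evaluates to the identity of $\Gamma_n$;
\item[(4)] $|\Gamma_n| > \sum_{i<n} |\Gamma_i| + (n+1) r_n$.
\end{enumerate}
For (4), take the product with a large cyclic group. Partition $\omega$ into consecutive intervals $I_n$ with $|I_n| = |\Gamma_n|$, and fix a free action of $\Gamma_n$ on $I_n$. Note that $|I_n| > 2^n$. Write $\ell(m) = n$ when $m \in I_n$.

\begin{Def} \label{def:thread}
A \emph{thread} is a set $p = \{\langle m_j, k_j \rangle : j \in \omega\} \subset \omega \times \omega$ such that $\ell(m_{j+1}) > \max\{\ell(m_j), \ell(k_j)\}$ for all $j$. Its \emph{support} is $\supp(p) = \{\ell(m_j) : j \in \omega\}$. A \emph{selector} is a sequence $\langle e_n : n \in \omega \rangle$ with $e_n \in I_n \times \omega$.
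\end{Def}
\begin{Def} \label{def:tame}
Let $\W$ be a family of decreasing sequences $\bar{W} = \langle W_j : j \in \omega \rangle$ of subsets of $\omega \times \omega$. A selector $\langle e_n : n \in \omega \rangle$ is \emph{$\W$-tame} if there are a compact metrizable space $K$ and points $x_n \in K$ with the following property. For each $x \in K$ there is $\bar{W} \in \W$ such that, for every $j$, some neighborhood $O$ of $x$ satisfies $e_n \in W_j$ for all but finitely many $n$ with $x_n \in O$.
\end{Def}
The next lemma is the main point. Threads that follow different members of $\W$ must have a.d.\ supports, but the member of $\W$ that suits a selector depends on the part of the selector at which we look. We break this circle by using Baire category twice, first to decide where to look and then to guess.
\begin{Lemma} \label{lem:guess}
If $|\W| \leq \kappa$, then there is a family $\PP$ of at most $\kappa$ threads such that
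\begin{enumerate}
\item[(5)] distinct members of $\PP$ have a.d.\ supports;
\item[(6)] for each $p = \{\langle m_j, k_j \rangle : j \in \omega\} \in \PP$ there is $\bar{W} \in \W$ with $\langle m_j, k_j \rangle \in W_j$ for all $j$;
\item[(7)] for each $\W$-tame selector $\langle e_n : n \in \omega \rangle$, some $p \in \PP$ contains $e_n$ for infinitely many $n$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Fix a bijection $n \mapsto \tau_n$ from $\omega$ onto $\omega^{<\omega}$, an injection $\# : 2^{<\omega} \times (\omega \times \omega)^{<\omega} \rightarrow \omega$, distinct reals $c_{\bar{W}} \in \CS$ for $\bar{W} \in \W$, and a nonmeager set $R \subset \BS$ of size at most $\kappa$. For $t \in R$ and $\bar{W} \in \W$, let $T(t, \bar{W})$ be the tree of all finite sequences $q$ of pairs $q(j) = \langle m_j, k_j \rangle$ such that for each $j < |q|$,
\begin{enumerate}
\item[(a)] $q(j) \in W_j$;
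\item[(b)] if $j > 0$, then $\ell(m_j) > \max\{\ell(m_{j-1}), \ell(k_{j-1})\}$;
\item[(c)] for some $d \geq j$, the sequence $\tau_{\ell(m_j)}$ extends
\[
(t \restrict d)^\frown \langle t(d) + 1 + \#(c_{\bar{W}} \restrict j, q \restrict j) \rangle.
\]
\end{enumerate}
A nonempty Polish space has either an isolated point or a dense $G_\delta$ subset homeomorphic to $\BS$, so it has a nonmeager subset of size at most $\nonM$. Let $Y(t, \bar{W})$ be such a subset of the space $[T(t, \bar{W})]$ of branches, or the empty set if there are no branches. Let $\PP$ consist of the ranges of all members of all the sets $Y(t, \bar{W})$. These are threads, $|\PP| \leq \kappa$, and (6) holds.

For (5), let $q \in Y(t, \bar{W})$ and $q' \in Y(t', \bar{W}')$, where $\langle t, \bar{W}, q \rangle \neq \langle t', \bar{W}', q' \rangle$. Suppose $n = \ell(m_j) = \ell(m'_{j'})$. Then $\tau_n$ extends both $t \restrict j$ and $t' \restrict j'$. If $t \neq t'$, this bounds $\min\{j, j'\}$. If $t = t'$, then in both instances of (c) the number $d$ is the first place where $\tau_n$ differs from $t$. So $j = j'$, $c_{\bar{W}} \restrict j = c_{\bar{W}'} \restrict j$, and $q \restrict j = q' \restrict j$, which again bounds $j$. In either case there are only finitely many such $n$.

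For (7), let $K$ and $\langle x_n : n \in \omega \rangle$ witness that $\langle e_n : n \in \omega \rangle$ is tame. Fix a countable base for $K$, and for a basic open set $O$ put $P_O = \{n : x_n \in O\}$. Say that $P \subset \omega$ is \emph{dense above} $s \in \omega^{<\omega}$ if for every $s' \supset s$ there is $n \in P$ with $\tau_n \supset s'$. There are then infinitely many such $n$ for each $s'$. Say that $P$ is \emph{empty above} $s$ if there is no $n \in P$ with $\tau_n \supset s$. For each $O$, the set of $t \in \BS$ having an initial segment above which $P_O$ is dense or empty is open and dense. Choose $t \in R$ in all of these sets.

We claim that there is $x \in K$ such that, for every basic neighborhood $O$ of $x$, the set $P_O$ is dense above some initial segment of $t$. If not, compactness gives finitely many basic open sets $O$ covering $K$ and an initial segment $s$ of $t$ above which each of these $P_O$ is empty. This is absurd, because $s = \tau_n$ for some $n$ and $x_n$ lies in one of the sets $O$.

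Let $\bar{W}$ be as in Definition \ref{def:tame} for this $x$. For every $j$, the set $\{n : e_n \in W_j\}$ almost contains $P_O$ for some basic neighborhood $O$ of $x$, so it is dense above $t \restrict d$ for all large $d$. Hence, if $q \in T(t, \bar{W})$ has length $j$, there are infinitely many $n$ such that $e_n \in W_j$ and $\tau_n$ is as required in (c). For all large enough such $n$ we have $q^\frown \langle e_n \rangle \in T(t, \bar{W})$. It follows that $[T(t, \bar{W})]$ is nonempty and that the branches which list infinitely many of the pairs $e_n$ form a dense $G_\delta$ subset of it. One of these branches lies in $Y(t, \bar{W})$.
\end{proof}

Whenever we apply Lemma \ref{lem:guess}, we will write $\PP$ as $\{p_h : h \in H'\}$, without repetitions, for some $H' \subset H$, and put $p_h = \emptyset$ for $h \in H \setminus H'$. We begin with functions, where the argument is simpler.
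\begin{Lemma} \label{lem:functions}
There is a MAD family in $\BS$ of size $\kappa$.
\end{Lemma}
\begin{proof}
For each $n$, code the members of $2^n$ bijectively by the integers below $2^n$. In this proof, if $m \in I_n$ and $k$ codes $\sigma \in 2^n$, we call $\sigma$ the \emph{label} of $\langle m, k \rangle$. If $k \geq 2^n$, the pair has no label. For $h \in H$ let $c_h \in \BS$ take the code of $h \restrict n$ as its constant value on $I_n$. These functions are pairwise a.d.

For $x \in \CS$ let $W^x_j$ be the set of pairs that have no label or have a label in $N^x_j$. Apply Lemma \ref{lem:guess} to the family $\W$ of all the sequences $\langle W^x_j : j \in \omega \rangle$. Let $g_h$ agree with $p_h$ on the domain of $p_h$ and with $c_h$ elsewhere. By (1), for all $h \in H$ and $x \in \CS$ the function $c_h$ is disjoint from some $W^x_j$. So by (6) every member of $\PP$ is a.d.\ from every $c_h$. Together with (5), this shows that the functions $g_h$ are pairwise a.d.

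Suppose that $g \in \BS$ is a.d.\ from every $g_h$. Choose $e_n \in g \restrict I_n$ without a label if possible. Otherwise, as $|I_n| > 2^n$, we can choose $e_n \in g \restrict I_n$ whose value is taken by $g$ at least twice on $I_n$. If $h \in H$ and $e_n$ has the label $h \restrict n$, then $g$ agrees with $c_h$ at two points of $I_n$, and hence with $g_h$ at one of them. So for each $h \in H$ this happens for only finitely many $n$.

Let $K = \CS$, and let $x_n \in K$ extend the label of $e_n$ if there is one and be arbitrary otherwise. Given $x \in K$ and $j$, take $r$ as in (2). If $n \geq r$ and $x_n \supset x \restrict r$, then $e_n \in W^x_j$ unless $x \in H$ and $e_n$ has the label $x \restrict n$. Thus the selector is $\W$-tame. By (7), $g$ has infinite intersection with some $p_h \subset g_h$, a contradiction.
\end{proof}

We turn to the group. For $h \in \CS$, let $b_h \in S_\infty$ act on each $I_n$ as the element of $\Gamma_n$ attached to $h \restrict n$. For a word $v$ over $\CS$, let $b_v$ be the corresponding product of the permutations $b_h^{\pm 1}$, and let $v \restrict n$ be the word over $2^n$ obtained by restricting each letter to $n$. So $b_v$ acts on $I_n$ as $v \restrict n$ does.

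From now on, the \emph{label} of a pair $\langle m, k \rangle$ with $m \in I_n$ is the reduced word over $2^n$ of length at most $n$ that sends $m$ to $k$, if there is one. It is unique by (3). For a finite set $F \subset \CS$ put $N^F_j = \bigcup_{x \in F} N^x_j$. Let $W^F_j$ be the set of all pairs $\langle m, k \rangle$ with $\ell(k) \geq \ell(m)$ that have no label, or a label of length at least $j$, or a label with a letter in $N^F_j$. The sequences $\langle W^F_j : j \in \omega \rangle$ are decreasing, and there are at most $\kappa$ of them. Apply Lemma \ref{lem:guess} to the family $\W$ of these sequences. Then
\begin{enumerate}
\item[(8)] $p_h \cap b_v$ is finite for every $h \in H$ and every word $v$ over $H$.
\end{enumerate}
To see this, we may assume that $v$ is reduced. Given $F$, use (1) to find $j > |v|$ such that no initial segment of a letter of $v$ is in $N^F_j$. For all large $n$, every pair in $b_v \restrict I_n$ has the label $v \restrict n$. So $b_v \cap W^F_j$ is finite, and (8) follows from (6).

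If $p_h = \{\langle m_j, k_j \rangle : j \in \omega\}$, then $\ell(m_j) \leq \ell(k_j) < \ell(m_{j+1})$. So each $I_n$ meets at most one of the sets $\{b_h(m_j), k_j\}$. Let $t_h$ be the permutation that exchanges $b_h(m)$ and $k$ for each $\langle m, k \rangle \in p_h$ and fixes all other points, and put $f_h = t_h \circ b_h$. Thus
\[
f_h(m) = k \quad \text{and} \quad f_h(b_h^{-1}(k)) = b_h(m) \quad \text{for } \langle m, k \rangle \in p_h,
\]
and $f_h$ agrees with $b_h$ elsewhere. For a word $v$ over $H$, let $f_v$ be the corresponding product of the permutations $f_h^{\pm 1}$. Let $G$ be the group of all the $f_v$. Each $f_h^{\pm 1}$ differs from $b_h^{\pm 1}$ at no more than two points of each $I_n$, and the $b_h$ preserve $I_n$. Therefore
\begin{enumerate}
\item[(9)] $f_v$ differs from $b_v$ at no more than $2|v|$ points of each $I_n$.
\end{enumerate}
It remains to verify that $G$ works.

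\begin{Lemma} \label{lem:cofinitary}
If $v$ is a nonempty reduced word over $H$, then $f_v$ has finitely many fixed points. So $G$ is a cofinitary group of size $\kappa$.
\end{Lemma}
\begin{proof}
After conjugating, we may assume that $v$ is cyclically reduced. Let $l = |v|$, and let $H_0$ be the set of letters of $v$. Using (5) and (8), choose $n_0 > l$ such that
\begin{enumerate}
\item[(a)] the members of $H_0$ have distinct restrictions to $n_0$;
\item[(b)] each $n \geq n_0$ is in $\supp(p_h)$ for at most one $h \in H_0$;
\item[(c)] if $h \in H_0$, $\langle m, k \rangle \in p_h$, and $\ell(m) \geq n_0$, then $b_u(m) \neq k$ for every word $u$ over $H_0$ of length at most $l + 2$.
\end{enumerate}
By (a) and (3), if $u$ is a nonempty reduced word over $H_0$ of length at most $l$, then $b_u$ has no fixed point in $I_n$ for any $n \geq n_0$.

Form the directed graph with an arc marked $h$ from $z$ to $f_h(z)$, for all $z \in \omega$ and $h \in H_0$. Call this arc \emph{old} if $f_h(z) = b_h(z)$, and \emph{new} otherwise. A fixed point of $f_v$ gives a closed walk of length $l$, each step of which crosses an arc forwards or backwards. We regard the steps as cyclically ordered. Since $v$ is cyclically reduced, consecutive steps never cross the same arc in opposite directions. Each point lies on at most $l$ of these walks. So if $f_v$ has infinitely many fixed points, one of the walks avoids $\bigcup_{n < n_0} I_n$. Fix it, and let $n \geq n_0$ be least such that the walk visits $I_n$.

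Old arcs do not leave $I_n$. So the walk uses a new arc with an end in $I_n$, since otherwise $b_v$ would have a fixed point in $I_n$. Any such arc comes from a pair $\langle m, k \rangle \in p_h$ with $h \in H_0$, and it joins $I_{\ell(m)}$ to $I_{\ell(k)}$. As $\ell(m) \leq \ell(k)$, the choice of $n$ gives $\ell(m) = n$. By (b), this determines $h$ and $\langle m, k \rangle$. Hence the only new arcs with an end in $I_n$ that the walk can use are
\[
m \rightarrow k \quad \text{and} \quad b_h^{-1}(k) \rightarrow b_h(m).
\]
Put $A = \{m, b_h(m)\}$ and $B = \{k, b_h^{-1}(k)\}$. By (c), no $b_u$ with $u$ a word over $H_0$ of length at most $l$ sends a point of $A$ to a point of $B$. In particular $A \cap B = \emptyset$. So each of the two arcs joins $A$ to $B$, and each point of $A$ is an end of exactly one of them.

Reversing the walk if necessary, we may assume that some step crosses one of these two arcs and arrives at a point $a \in A$. Follow the walk from there until it is next about to cross a new arc, and let $a'$ be the point reached. Only old arcs were used in between, so $a' = b_u(a) \in I_n$ for a reduced word $u$ over $H_0$ of length less than $l$. The next step crosses one of our two arcs, so $a' \in A \cup B$, and therefore $a' \in A$.

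If $a' = a$, then $u$ is empty. The walk then leaves $a$ along the arc by which it has just arrived, which is impossible. If $a' \neq a$, then $a' = b_h^{\epsilon}(a)$ for some $\epsilon = \pm 1$, and so $u = h^{\epsilon}$. The walk then crosses an arc marked $h$ from $m$ to $b_h(m)$. There is no such arc, because $f_h(m) = k \neq b_h(m)$.
\end{proof}

\begin{Lemma} \label{lem:maximal}
Every injective $g \in \BS$ has infinite intersection with some member of $G$.
\end{Lemma}
\begin{proof}
Suppose that $g$ is a.d.\ from every member of $G$. By (4) and the injectivity of $g$, more than $(n+1) r_n$ of the pairs $\langle m, k \rangle \in g \restrict I_n$ satisfy $\ell(k) \geq n$. Let $e_n$ be one of these without a label, if possible. Otherwise let $e_n$ be one whose label $u_n$ is shared by more than $n$ pairs in $g \restrict I_n$. If $v$ is a word over $H$, $n > 2|v|$, and $u_n = v \restrict n$, then $g$ agrees with $b_v$ at more than $n$ points of $I_n$, and hence with $f_v$ at one of them by (9). So for each word $v$ over $H$ there are only finitely many $n$ with $u_n = v \restrict n$.

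The words over $\CS$ of length $l$, reduced or not, form the compact space $(\CS \times \{1, -1\})^l$. Let $K$ be the one point compactification of the disjoint union of these spaces. If $e_n$ has no label, let $x_n = \infty$. Otherwise let $x_n$ be any word over $\CS$ with $x_n \restrict n = u_n$. We check that this makes the selector $\W$-tame.

At the point $\infty$ take $F = \emptyset$. Given $j$, let $O$ consist of $\infty$ and all words of length at least $j$. Then $e_n \in W^F_j$ whenever $x_n \in O$.

At a word $v = y_1^{\epsilon_1} \cdots y_l^{\epsilon_l}$ take $F = \{y_1, \dots, y_l\}$. Given $j$, choose $r$ that satisfies (2) for every $y_i$. Let $O$ be the set of words of length $l$, with the same exponents as $v$, whose $i$th letter extends $y_i \restrict r$ for each $i$. Suppose $n \geq r$ and $x_n \in O$. By (2), either some letter of $u_n$ is in $N^F_j$, or every $y_i$ is in $H$ and $u_n = v \restrict n$. In the first case $e_n \in W^F_j$, and the second case occurs only finitely often.

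By (7), $g$ has infinite intersection with some $p_h \subset f_h$, a contradiction.
\end{proof}

By Lemmas \ref{lem:cofinitary} and \ref{lem:maximal}, $G$ is a MAD family in $S_\infty$. Since cofinitary groups are a.d.\ families, $G$ is also a maximal cofinitary group. Together with Lemma \ref{lem:functions}, this proves that (a) implies (b), (c), and (d) in Theorem \ref{thm:main}.

\section{Enclosed cardinals} \label{sec:enclosed}
Let $Z$ be a $G_\delta$ subset of $\CS$, and let $R_n \subset Z^n$ be given for $n \geq 1$. Call $D \subset Z$ \emph{discrete} if no tuple of distinct members of $D$ belongs to any $R_n$.
\begin{Lemma} \label{lem:discrete}
If every $R_n$ is $\mathbf{\Sigma}^0_3$, then every infinite maximal discrete set is enclosed.
\end{Lemma}
\begin{proof}
Let $D$ be such a set. Take a tuple $\bar{d}$ of $n - 1$ distinct members of $D$ and a place $i < n$. Consider the set of all $z \in Z$ not occurring in $\bar{d}$ such that inserting $z$ into $\bar{d}$ at place $i$ gives a member of $R_n$. This set is a countable union of $G_\delta$ sets, and it misses $D$ because $D$ is discrete. There are at most $|D|$ such sets, and they cover $Z \setminus D$ because $D$ is maximal. Finally, $\CS \setminus Z$ is a countable union of closed sets.
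\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to derive (a) from each of (b), (c), and (d). The inequality $\kappa \geq \nonM$ is proved in \cite{BSZ} for (b) and (c). For (d) it follows from the fact that $\nonM$ is the least size of a family in $\BS$ such that every function has infinite intersection with one of its members \cite[Theorem 2.4.7]{BJ}.

The spaces $\BS$ and $S_\infty$ are homeomorphic to $G_\delta$ subsets of $\CS$. In (c) and (d), apply Lemma \ref{lem:discrete} to the $G_\delta$ relation of having infinite intersection. In (b), let $R_n$ be the set of $n$-tuples that generate a group which is not cofinitary. Membership in $R_n$ says that the value of some word is not the identity and has infinitely many fixed points, so $R_n$ is $\mathbf{\Sigma}^0_3$. A maximal cofinitary group is a maximal discrete set for these relations.
\end{proof}

The covering of the plane used in the next lemma comes from \cite{GKKS}, and the inequality is a weak form of a theorem of Geschke \cite{Ge}. We include the short proofs.
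\begin{Lemma} \label{lem:hm}
$\hm \geq \nonM$, and $\hm$ is enclosed.
\end{Lemma}
\begin{proof}
Fix $\hm$ many homogeneous sets covering $\CS$. Passing to closures, we may assume that they are closed.

Code $g \in \BS$ by the concatenation $x_g \in \CS$ of the strings $0^{2g(n)}1$. If $g$ and $g'$ first differ at $n$, then $x_g$ and $x_{g'}$ first differ at a place with the parity of $n$. So for each $C$ in the cover there is $\pi_C : \omega^{<\omega} \rightarrow \omega$ such that, whenever $x_g \in C$, the equation $g(n) = \pi_C(g \restrict n)$ holds for all even $n$ or for all odd $n$. Given any $\pi : \omega^{<\omega} \rightarrow \omega$, define $g$ recursively by $g(n) = \pi(g \restrict n)$, and choose $C$ with $x_g \in C$. Then $\pi$ and $\pi_C$ agree infinitely often. By the characterization of $\nonM$ just quoted, $\hm \geq \nonM$.

Now identify $\CS$ with $\CS \times \CS$ by interleaving. A homogeneous set either meets every vertical line at most once or meets every horizontal line at most once. We therefore have a family $\mathscr{F}$ of at most $\hm$ partial functions with compact graphs such that, for all $x, z \in \CS$, some $f \in \mathscr{F}$ satisfies $f(x) = z$ or $f(z) = x$. If $\hm = \cc$, then $\CS$ is an enclosed set of the right size. Otherwise take a set $H$ of size $\hm$ that is closed under $\mathscr{F}$, and fix $z \notin H$. The sets $f^{-1}\{z\}$ for $f \in \mathscr{F}$ are closed and miss $H$. Every real outside all of them is one of the at most $\hm$ points $f(z)$. So $H$ is enclosed.
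\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
In each case we verify condition (a) of Theorem \ref{thm:main}.

For (a), a maximal independent family is a maximal discrete set for the $F_\sigma$ relations which say that some Boolean combination is finite. Its size is enclosed by Lemma \ref{lem:discrete}, and it is at least $\nonM$ because $\cofM \leq \ii$ \cite{BHH}. Part (b) is Lemma \ref{lem:hm}. For (c), a MAD family in $\cube$ is enclosed by Lemma \ref{lem:discrete}; the last sentence follows because $\nonM \leq \ag$.

For (d), let $H$ contain one point from each piece of the partition. Removing this point from its piece leaves a Borel set, which is a union of at most $\dd \leq \kappa$ compact sets. So $H$ is enclosed.

For (e), let $\kappa$ be a singular limit of members of $\mathcal{S}$. Choose an enclosed set $H$ with $\cf(\kappa) \leq |H| < \kappa$, and for $h \in H$ choose enclosed sets $H_h$ whose sizes are below $\kappa$ and cofinal in $\kappa$. The set $\bigcup_{h \in H} \{h\} \times H_h \subset \CS \times \CS$ has size $\kappa$. Its complement is the union of $(\CS \setminus H) \times \CS$ and the sets $\{h\} \times (\CS \setminus H_h)$, and so it is a union of at most $\kappa$ many $G_\delta$ sets.
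\end{proof}

\section{Remarks and Questions} \label{sec:questions}
Theorem \ref{thm:main} explains why $\aleph_1$ is special. Suppose $\langle g_\alpha : \alpha < \omega_1 \rangle$ is an unbounded sequence in $\BS$ that is strictly increasing modulo finite. The sets
\[
\{g : g(n) \leq g_\alpha(n) \text{ for infinitely many } n\} \setminus \{g_\beta : \beta \leq \alpha\}
\]
are $G_\delta$, and their union is the complement of $\{g_\alpha : \alpha < \omega_1\}$. So $\aleph_1$ is enclosed whenever $\nonM = \aleph_1$, and then $\ag = \aleph_1$. In the random model, on the other hand, $\aleph_1$ is enclosed but smaller than $\nonM$. In the model of \cite{FT}, $\ag$ has countable cofinality and so exceeds $\nonM$, which means that $\nonM$ is not enclosed there. Thus neither half of condition (a) can be dropped.

The method does not give an upper bound for $\am$. A function has a value on every interval $I_n$, and Lemma \ref{lem:guess} needs this. In particular we do not claim that the family of Lemma \ref{lem:functions} is maximal with respect to infinite partial functions, as the family in \cite{RS} is. By \cite{PG}, the first question below has a positive answer when $\hm = \aleph_1$.
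\begin{Question}
Is $\am \leq \hm$?
\end{Question}
\begin{Question}
If $\kappa \geq \am$ is enclosed, is there a MAD family in $\cube$ of size $\kappa$?
\end{Question}
For $\kappa \geq \dd$, the $G_\delta$ sets in Definition \ref{def:enclosed} may be replaced by arbitrary analytic sets, since each of these is a union of at most $\dd$ compact sets. We do not know whether $\dd$ is needed here.
\begin{Question}
Suppose $\CS$ can be partitioned into $\kappa \geq \nonM$ nonempty Borel sets. Is $\kappa$ enclosed?
\end{Question}

\begin{thebibliography}{99}
\bibitem{BHH} B. Balcar, F. Hern\'andez-Hern\'andez, and M. Hru\v{s}\'ak, \emph{Combinatorics of dense subsets of the rationals}, Fund. Math. \textbf{183} (2004), 59--80.
\bibitem{BJ} T. Bartoszy\'nski and H. Judah, \emph{Set theory: on the structure of the real line}, A K Peters, 1995.
\bibitem{BSZ} J. Brendle, O. Spinas, and Y. Zhang, \emph{Uniformity of the meager ideal and maximal cofinitary groups}, J. Algebra \textbf{232} (2000), 209--225.
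\bibitem{FSS} V. Fischer, L. Schembecker, and D. Schrittesser, \emph{Cofinitary groups and projective well-orders}, arXiv:2312.16618.
\bibitem{FSc} V. Fischer and D. Schrittesser, \emph{A Sacks indestructible co-analytic maximal eventually different family}, arXiv:1811.05574.
\bibitem{FSw} V. Fischer and C. B. Switzer, \emph{Tight eventually different families}, arXiv:2104.11291.
\bibitem{FT} V. Fischer and A. T\"ornquist, \emph{Template iterations and maximal cofinitary groups}, Fund. Math. \textbf{230} (2015), 205--236.
\bibitem{Ge} S. Geschke, \emph{A dual open coloring axiom}, Ann. Pure Appl. Logic \textbf{140} (2006), 40--51.
\bibitem{GKKS} S. Geschke, M. Kojman, W. Kubi\'s, and R. Schipperus, \emph{Convex decompositions in the plane and continuous pair colorings of the irrationals}, Israel J. Math. \textbf{131} (2002), 285--317.
\bibitem{He} S. H. Hechler, \emph{Short complete nested sequences in $\beta N \setminus N$ and small maximal almost-disjoint families}, General Topology Appl. \textbf{2} (1972), 139--149.
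\bibitem{HS1} H. Horowitz and S. Shelah, \emph{A Borel maximal eventually different family}, arXiv:1605.07123.
\bibitem{HS2} H. Horowitz and S. Shelah, \emph{A Borel maximal cofinitary group}, arXiv:1610.01344.
\bibitem{KZ} B. Kastermans and Y. Zhang, \emph{Cardinal invariants related to permutation groups}, Ann. Pure Appl. Logic \textbf{143} (2006), 139--146.
\bibitem{MS} S. Mejak and D. Schrittesser, \emph{Definability of maximal cofinitary groups}, arXiv:2212.05318.
\bibitem{PG} J. de J. Pelayo G\'omez, \emph{$\dd = \omega_1$ implies $\am = \omega_1$}, arXiv:2610.00639.
\bibitem{RS} D. Raghavan and S. Shelah, \emph{Comparing the closed almost disjointness and dominating numbers}, arXiv:1110.6690.
\bibitem{Sc} D. Schrittesser, \emph{Constructing maximal cofinitary groups}, arXiv:2105.11318.
\bibitem{Sh} S. Shelah, \emph{Two cardinal invariants of the continuum $(\dd < \am)$ and FS linearly ordered iterated forcing}, Acta Math. \textbf{192} (2004), 187--223.
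\end{thebibliography}
\end{document}
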